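# Routing Open Shop Has Approximation Threshold Θ(log log log m)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Routing Open Shop problem (ROS), in which $m$ machines travel through a metric space to process jobs located at its points. A job can be handled by only one machine at a time, and the goal is to finish all the work and return to the depot as early as possible. The best known approximation ratio is $O(\log m)$, and it has been open whether a constant ratio is achievable.

We first give a randomized $O(\log\log\log m)$-approximation. We then show that, even on the line, no constant ratio is achievable unless NP = RP, and that our ratio is optimal up to a constant factor unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{O(\log\log n)})$. Finally, with no complexity assumption, we show that the worst-case ratio between the optimal makespan and the standard lower bound is $\Theta(\log\log\log m)$.

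## 1 Introduction

In the classical open shop problem, every job needs an operation from every machine, and these operations may be performed in any order. We consider the version with mobile machines, the Routing Open Shop problem (ROS) of Averbakh, Berman and Chernykh [1, 2]. Here the jobs stay in place, and the machines travel between them, starting and ending at a depot. This models, for example, specialists who maintain equipment at several sites. With one machine ROS is the metric Traveling Salesperson Problem, and with one location it is the open shop.

Both special cases have simple 2-approximations, but the known ratios for ROS grow with the number $m$ of machines. Averbakh et al. [2] obtained the ratio $(m+4)/2$. Chernykh, Kononov and Sevastyanov [3] improved it to $O(\sqrt m)$. Yu and Zhang [19] reached $O(\log m\,(\log\log m)^{1+\epsilon})$ through a reduction to the flow shop, and Kononov [12] gave the best ratio to date, $O(\log m)$. Whether a constant ratio is possible has remained open; see, e.g., Chernykh and Lgotina [4, Section 1].

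In this work, we answer this question negatively and determine the order of the best possible ratio.

### 1.1 Our contributions and techniques

Let LB be the maximum of the length of a shortest tour, the largest total processing time of a machine, and the largest total processing time of a job. It is a lower bound on the optimal makespan OPT, and it is within a factor 2 of the standard lower bound of [1].

Our algorithm, given in Section 3, sends the machines around one tour several times. On each trip they skip conflicting operations, and the remaining load drops from $\delta$ to $O(\delta^2)$. Once it is below $1/\log^2 m$, one more trip suffices.

**Theorem 1 (Approximation).** *There is a randomized algorithm for ROS, with polynomial expected running time, that always returns a schedule of makespan $O(\log\log\log m)\cdot\mathrm{LB}$.*

Our main technical contribution, in Sections 4 and 5, is a matching lower bound.

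**Theorem 2 (Hardness).** *Even on the line, ROS has no polynomial-time constant-factor approximation unless NP = RP. Moreover, for some $\epsilon>0$, it has no polynomial-time $(\epsilon\log\log\log m)$-approximation for large $m$ unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{O(\log\log n)})$. Both statements cover randomized algorithms.*

We reduce from 3-coloring. A proper coloring lets us group the machines into convoys that suit all jobs simultaneously. If the graph is far from 3-colorable, most visits to a typical job happen in crowds that are either too dense to be served or very sparse. In the sparse case, long operations block visits of machines with shorter operations. We show that blocking one more visit of a machine reduces the affected fraction of the work only polynomially. Eventually some operation has all its visits blocked.

Applying the construction to a fixed graph gives an unconditional result.

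**Theorem 3 (Gap).** *The supremum of $\mathrm{OPT}/\mathrm{LB}$ over instances with $m$ machines is $\Theta(\log\log\log m)$, both on the line and in general metrics.*

Table 1 compares these results with earlier ones.

| | Previous work | This paper |
|---|---|---|
| Approximation ratio | $O(\log m)$ [12] | $O(\log\log\log m)$ |
| Hardness | $4/3$, from the open shop [14] | $\Omega(\log\log\log m)$ |
| Worst-case OPT/LB | $O(\log m)$ [12] | $\Theta(\log\log\log m)$ |

*Table 1. Bounds for ROS. The hardness in [14] assumes only P ≠ NP.*

### 1.2 Further related works

Random delays in shop scheduling go back to Leighton, Maggs and Rao [13] and to Shmoys, Stein and Wein [18]. The repeated squaring of the load resembles multiple-choice hashing [11].

Operation lengths on widely separated scales were used for job shop and flow shop lower bounds by Feige and Scheideler [8] and by Mastrolilli and Svensson [15]. Recently, Ma et al. [14] proved that the approximation threshold of the flow shop is $\Theta(\log m)$, using projection games to synchronize jobs. These lower bounds rely on short operations that force a wait. In ROS, such operations can be postponed to a later trip.

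Our reduction also uses the symmetry of 3-colorings as in Feige et al. [6], the operator approach to parallel repetition of Dinur and Steurer [5], uninformative coordinates in the spirit of Feige and Kilian [7], and the matching argument behind $d$-ary cuckoo hashing [9].

## 2 Preliminaries

**Routing Open Shop.** The input consists of a metric space with a depot, $m$ machines, and jobs located at points of the space. Every machine has one operation, of a given nonnegative length, on every job. It must perform this operation at the job's location and without interruption. Operations sharing a machine or a job must not overlap. The machines start at the depot at time 0 and move with at most unit speed. The makespan is the time at which all of them have finished and returned.

The *load* of a set of operations is the largest total length that it places on one machine or one job. In upper bounds, $\log\log\log m$ is read as 1 for small $m$.

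**Passes.** Fix a tour of length $T$ that starts at the depot, and order the jobs along it.

**Definition 4 (Pass).** A *pass* for a set of operations is a schedule for them that ignores travel times and in which every machine processes its jobs in tour order. Its *length* is its last completion time.

The following connection to the flow shop underlies [12, 19].

**Lemma 5.** *A partition of the operations into passes of lengths $t_1,\dots,t_z$ yields a schedule of makespan at most $zT+\sum_i t_i$.*

*Proof.* Run the passes one after another. Within a pass, delay each operation by the distance from the depot to its job along the tour. Operations of one job receive the same delay, and the additional delay between consecutive operations of a machine covers its travel. All machines are back after time $t_i+T$. ∎

**Tools.** Call a graph *$\gamma$-far* if every 3-coloring leaves at least a $\gamma$ fraction of its edges monochromatic. We use four known results.

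- *Chernoff bound.* A sum of independent variables in $[0,b]$ with mean at most $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/(3b)}$.
- *Local lemma* [16]. Consider efficiently checkable events determined by independent variables. Suppose each has probability at most $p$ and shares variables with at most $d$ others, where $ep(d+1)\le1$. Then an assignment avoiding all of them can be found in expected polynomial time.
- *Equal lengths* [13]. A set of operations of equal length and load $\delta$ has a pass of length $O(\delta)$. This is the congestion-plus-dilation theorem, with machines as packets and jobs as edges.
- *Gap 3-coloring* [17]. For some $\gamma>0$, it is NP-hard to distinguish 3-colorable graphs from $\gamma$-far graphs.

## 3 Pass-based framework: the SWEEP algorithm

We use two kinds of passes. The first schedules everything but loses a polylogarithmic factor. Its proof follows [10, 18].

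**Lemma 6 (Cleanup).** *Let $D\ge2$ be an integer. For operations of length at least $1/D$ and load at most $\delta\le1$, a pass of length $O(\delta\log^2D)$ can be found in expected time polynomial in $D$ and the input size.*

*Proof.* Assume that there is an operation, so $\delta\ge1/D$. Take $1/D$ as the time unit and round the lengths up to integers. The load is now at most $\Delta$, where $\Delta$ is the power of two in $[2\delta D,4\delta D)$.

Let each machine run its operations back to back, in tour order, after an independent uniform delay in $\{0,\dots,\Delta-1\}$. The number of operations on a given job in a given unit interval is a sum of independent indicators with mean at most 1. It reaches $b$ with probability at most $1/b!$. Every machine and job has at most $D$ operations, so each such event shares variables with at most $8D^3$ others. The local lemma makes all these numbers at most $b=O(\log D)$.

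Assign each operation to the smallest dyadic subinterval of $[0,2\Delta)$ containing it. The midpoint of that interval lies in the interior of the operation. Hence an interval receives at most one operation per machine and at most $b$ per job, and these can be executed within $b$ times its length. Executing the intervals by increasing midpoint preserves the order on every machine. This takes $O(b\Delta\log\Delta)$ units in total. ∎

The second kind has constant length but leaves some operations out. Let $D_0$ be a sufficiently large constant.

**Lemma 7 (Squaring).** *Let $D>D_0$ be an integer and let $\log^{-2}D\le\delta\le1/24$. Consider operations with lengths in $[1/D,\log^{-9}D]$ and load at most $\delta$. In expected time polynomial in $D$ and the input size, we can find a pass of length at most 4 for some of them, such that the others have load at most $12\delta^2$.*

*Proof.* Let $F=\lceil\log^4D\rceil$. Every length is at most $\delta/(F\log^2D)$. Put an operation in *chunk* $\lfloor yF/\delta\rfloor$ of its machine, where $y$ is the total length of the machine's earlier operations. A chunk has total length at most $2\delta/F$.

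Each machine draws an independent uniform offset in $\{0,\dots,F-1\}$. The *frame* of a chunk is its index plus this offset. A job receives total length more than $2\delta/F$ in a given frame with probability at most $e^{-(\log^2D)/3}$. Each such event shares variables with $D^{O(1)}$ others, so the local lemma avoids them all. Fix these offsets.

Give the fewer than $2F$ frames consecutive time windows of length $2/F$. Run each chunk back to back in its window, after an independent uniform delay in $\{0,\dots,D-1\}/(DF)$. Drop every operation that overlaps another operation of the same job that is at least as long. What remains is a pass.

Consider an operation, and another one of the same job and frame whose length $p$ is at least as large. They overlap with probability at most $(2pDF+1)/D\le3pF$. So an operation is dropped with probability at most $3F\cdot2\delta/F=6\delta$.

The dropped length of a machine or job is a sum, over frames, of independent variables in $[0,2\delta/F]$, with mean at most $6\delta^2$. It exceeds $12\delta^2$ with probability at most $e^{-\delta F}\le e^{-\log^2D}$. Again each event shares variables with $D^{O(1)}$ others, and the local lemma applies. ∎

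We can now state the algorithm. We assume that some operation has positive length, since otherwise one tour suffices.

> **Algorithm 1: SWEEP**
>
> 1. Compute a tour at most twice as long as a shortest one. Scale time so that the load of all operations is $1/24$.
> 2. Greedily merge consecutive jobs into groups of total length at most $1/24$. Treat each group as one job, adding up the lengths for each machine.
> 3. Set $D=2m^2$. In one pass, execute the operations shorter than $1/D$ one at a time.
> 4. While $D>D_0$:
>    - Select the remaining operations of length at most $\log^{-9}D$, and set $\delta=1/24$.
>    - While $\delta\ge\log^{-2}D$, apply Lemma 7 to the unscheduled selected operations and set $\delta\leftarrow12\delta^2$.
>    - Apply Lemma 6 to the rest of the selected operations, and set $D\leftarrow\lceil\log^9D\rceil$.
> 5. Apply Lemma 6 to all remaining operations. Combine the passes by Lemma 5.

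*Proof of Theorem 1.* Two consecutive groups have total length more than $1/24$, so there are at most $2m$ groups. Thus the pass in Step 3 has length at most 1. A pass for groups gives a pass for the original jobs by expanding each merged operation in tour order.

At the start of each iteration of Step 4, all remaining lengths are at least $1/D$. The quantity $12\delta$ starts at $1/2$ and is repeatedly squared. So the iteration produces $O(\log\log\log D)$ passes, each of length $O(1)$. For large $D_0$, the value of $\log\log\log D$ at least halves between iterations. Step 5 produces a pass of length $O(1)$.

In total there are $O(\log\log\log m)$ passes, and each costs $O(1)+T=O(\mathrm{LB})$. ∎

## 4 A family of hard instances on the line

Fix $\gamma>0$, a graph $G$ with edge set $E$, and a sufficiently large integer $c$. We construct a random instance whose optimum is $O(1)$ if $G$ is 3-colorable and exceeds $c$ if $G$ is $\gamma$-far.

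**Parameters.** Set
$$k=30c,\qquad I=100k,\qquad w_h=3^{-k5^h},\qquad N_0=1,\qquad N_{h+1}=w_h^{-2},$$
$$N=N_{k+1},\qquad J=N^2,\qquad\lambda=N^{-4},\qquad\theta=1-\gamma^2/128.$$
Let $q$ be the least positive integer with $3^q\ge N$ and $(2q+1)\theta^{2q}\le\lambda^6$. Further, set
$$s_i=3^{qi},\qquad s=s_I,\qquad L=\lceil400k\ln(1+s)\rceil,\qquad K=s^L,$$
$$Q=6^{2qI},\qquad Z=2^{KQ},\qquad W=QZ.$$
Note that $Q\le K$, and that $qI$ and $\log K$ are both $2^{O(c)}$.

### 4.1 Literals and views

Let $V_0$ consist of the pairs $(e,\alpha)$, where $e\in E$ and $\alpha$ is one of the six proper 3-colorings of the two endpoints of $e$. A *literal* is an element of $V=V_0^{2qI}$. We divide its coordinates into $I$ groups of $2q$.

**Definition 8 (View).** The *edge view* of a group reveals the edge in each coordinate. A *vertex view* selects $q$ of the $2q$ coordinates uniformly at random. In each selected coordinate $(e,\alpha)$, it reveals only a random endpoint $y$ of $e$ and the color $\alpha(y)$. It reveals nothing about the other coordinates.

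For $1\le i\le I$, a *level-$i$ view* $X_i$ of a uniformly random literal consists of independent vertex views of the first $i$ groups and edge views of the others.

We identify a view $X$ with the set of literals consistent with it. Given $X$, the literal is uniform on this set. We write $f(X)$ for the average of a function $f$ over $X$.

**Lemma 9 (Views).** *If $G$ is $\gamma$-far, then every $f:V\to\mathbb R_{\ge0}$ satisfies*
$$\sum_{i=1}^I\mathbb E\big[f(X_i)\,\mathbf 1\{\lambda<f(X_i)/s_i<1/\lambda\}\big]\le2\,\mathbb Ef.$$

*Proof.* **One coordinate.** Draw a uniform edge $e$. Let $y=\bot$ with probability $1/2$, and otherwise let $y$ be a random endpoint of $e$. Give $\alpha(\bot)$ a fixed dummy value. For $\xi:V_0\to\mathbb R_{\ge0}$, define
$$(\mathsf S\xi)(e)=\sum_\alpha\xi(e,\alpha),\qquad(\mathsf A\xi)(y,\beta)=\mathbb E_{e\mid y}\sum_{\alpha:\,\alpha(y)=\beta}\xi(e,\alpha).$$
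We use the $L^2$ norms given by $\mathbb E_e$ and $\mathbb E_y\sum_\beta$, respectively. Let $\mathsf A_1$ be the version of $\mathsf A$ conditioned on $y\ne\bot$. Nonnegativity and Jensen's inequality give $\|\mathsf A_1\xi\|\le\|\mathsf S\xi\|$.

Suppose that $\pi\ge0$ and $\mathsf S\pi\equiv1$. Color each vertex $y$ with a $\beta$ maximizing $(\mathsf A_1\pi)(y,\beta)$. On a monochromatic edge, every $\alpha$ disagrees with this coloring at some endpoint. Therefore
$$\|\mathsf A_1\pi\|^2\le\mathbb E_y\max_\beta(\mathsf A_1\pi)(y,\beta)\le1-\gamma/2.$$

Write a general nonzero $\xi$ as $F\pi$, where $F=\mathsf S\xi$ and $\mathsf S\pi\equiv1$. Normalize $\|F\|=1$ and let $\sigma^2=\operatorname{Var}F$. From $\xi\le(\mathbb EF)\pi+|F-\mathbb EF|\pi$ we get $\|\mathsf A_1\xi\|\le\min\{1,\,1-\gamma/4+\sigma\}$. Distinguishing $\sigma\ge\gamma/8$ from $\sigma<\gamma/8$ now gives
$$\|\mathsf A\xi\|^2=\tfrac12(1-\sigma^2)+\tfrac12\|\mathsf A_1\xi\|^2\le\theta\|\mathsf S\xi\|^2.$$

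**One group.** Both operators preserve nonnegativity. Applying the last inequality one coordinate at a time gives $\|\mathsf A^{\otimes2q}\xi\|^2\le\theta^{2q}\|\mathsf S^{\otimes2q}\xi\|^2$ for all $\xi\ge0$ on $V_0^{2q}$. Let $\mathsf A_*$ be $\mathsf A^{\otimes2q}$ conditioned on exactly $q$ coordinates being $\bot$. This event has probability at least $1/(2q+1)$, so
$$\|\mathsf A_*\xi\|\le\lambda^3\|\mathsf S^{\otimes2q}\xi\|.$$

Take a nonzero $f\ge0$ on $V_0^{2q}$ and let $F=\mathsf S^{\otimes2q}f$. The average of $f$ on an edge view $e$ is $F(e)/6^{2q}$. On a vertex view $(y,\beta)$ it is $3^q(\mathsf A_*f)(y,\beta)/6^{2q}$.

Draw $(e,\alpha)$ with probability proportional to $f$, and then a vertex view of it. The second average exceeds $\lambda^23^q$ times the first exactly when $(\mathsf A_*f)(y,\beta)>\lambda^2F(e)$. Bound the indicator of this event by $\sqrt{(\mathsf A_*f)(y,\beta)/(\lambda^2F(e))}$. With $0/0=0$, Cauchy–Schwarz shows that its probability is at most
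$$\frac{\big\langle\mathsf A_*(f/\sqrt F),\sqrt{\mathsf A_*f}\big\rangle}{\lambda\,\mathbb EF}\le\frac{\lambda^3\sqrt{\mathbb EF}\cdot\sqrt{\mathbb EF}}{\lambda\,\mathbb EF}=\lambda^2.\tag{1}$$

**All groups.** Now let $f$ be defined on $V$. Draw a literal with probability proportional to $f$, draw both views of every group, and form $X_1,\dots,X_I$ from them. The views $X_i$ and $X_{i+1}$ differ only in group $i+1$. Condition on their common part, average $f$ over it, and apply (1). We get
$$f(X_{i+1})/s_{i+1}\le\lambda^2f(X_i)/s_i$$
except with probability $\lambda^2$. If this holds for all $i$, then at most one of the ratios $f(X_i)/s_i$ lies in $(\lambda,1/\lambda)$. So the expected number of such ratios is at most $1+I^2\lambda^2\le2$. This expectation, multiplied by $\mathbb Ef$, is the sum in the lemma. ∎

### 4.2 Jobs and machines

The machines are divided into *classes* $1,\dots,K$. For $0\le j\le L$, cut this sequence into intervals of $s^j$ classes, called *$j$-intervals*.

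**Definition 10 (Type).** A random *level-$i$ type* consists of a level-$i$ view $X$ and, independently, the following choices. Choose $j\in\{1,\dots,L\}$ and a $j$-interval uniformly. Cut the interval into $s_i$ equal consecutive parts, and choose one class from each part, uniformly and independently. Let $S$ be the set of chosen classes.

Given $j$, each class belongs to $S$ with probability $s_i/K$. All type probabilities are multiples of $1/Y$, where $Y=|V|\,4^{qI}\binom{2q}{q}^ILK^{s+1}$. Set
$$r=2IJW^2\lceil\ln|V|\rceil,\qquad R=K|V|r^K(cr^K+1)^k,\qquad M=R^2YZK|V|.$$

**Jobs.** The depot is 0, and the locations are the multiples of $r^{-K}$ in $[0,1)$. Each location has $M$ jobs of each level $1,\dots,I$, with types in exact proportion to their probabilities. We write $X_a$ and $S_a$ for the view and the class set of job $a$.

**Machines.** Let
$$p_g=\frac1{Ir^g},\qquad P_g=\frac{M}{K|V|p_g}.$$
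For each class $g$, literal $v$ and location $o<r^{-g}$, create $P_g$ machines. Their *stops* are the $r^g$ locations congruent to $o$ modulo $r^{-g}$. Thus every location is a stop of exactly $P_g$ machines of class $g$ and literal $v$.

**Operations.** At each of its stops and for each level $i$, such a machine independently draws one job of that location and level. It draws job $a$ with probability
$$\frac{K|V|}{Ms_i|X_a|}\,\mathbf 1\{g\in S_a,\ v\in X_a\}.$$
These probabilities sum to 1, because $\Pr[X\mid v]=\Pr[X]\,|V|/|X|$ for $v\in X$. The machine's operation on the drawn job has length $p_g$. All other operations have length zero, and we ignore them unless stated otherwise.

There are $m=MIr^K$ machines, $m/K$ in each class, and also $m$ jobs. Since $\ln r=O(K^2+\ln\ln|V|)$, we have
$$\ln m=O(\ln|V|+K^4\ln\ln|V|).\tag{2}$$

Every machine has total length 1. A job $a$ of level $i$ receives expected length $1/(s_i|X_a|)$ from each pair $(g,v)\in S_a\times X_a$, and hence expected total length 1. By the Chernoff bound, $\mathrm{LB}\le2$ except with probability $me^{-r/3}\le0.01$.

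## 5 Makespan bounds for the hard instances

We treat 3-colorable graphs first and far graphs second, and then derive Theorems 2 and 3.

### 5.1 Colorable graphs

**Lemma 11 (Completeness).** *There is an absolute constant $C_0$ such that, if $G$ is 3-colorable, then $\mathrm{OPT}\le C_0$ with probability at least $0.99$.*

*Proof.* Fix a proper coloring $\psi$. For each $(e,\alpha)\in V_0$, exactly one permutation of the three colors maps $\psi|_e$ to $\alpha$. Let $\chi(v)$ be the tuple of these permutations for a literal $v$. It has $Q$ possible values.

In a coordinate where a view reveals $(y,\beta)$, the permutation is uniform on the two that map $\psi(y)$ to $\beta$. In any other coordinate it is uniform on all six. Hence $\chi$ is uniform on $Q/s_i$ values over every level-$i$ view.

Split the $P_g$ machines with the same $(g,v,o)$ into $Z$ equal parts, numbered by $z\in[Z]$. A *convoy* consists of all machines with the same $(g,\chi(v),z)$. The convoys that can draw a given job form a set $\mathcal A\times[Z]$ with $|\mathcal A|=Q$. Each of these $W$ convoys contributes expected length $1/W$ to the job. All contributions to all jobs are at most $2/W$, except with probability $mWe^{-r/(3W)}$. This is at most $0.01$ by (2), since $r/(3W)\ge2^K\ln|V|$.

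Next, give each convoy three independent uniform *delays* in $\{1,\dots,4W\}$. For a fixed $\mathcal A$, we want distinct representative delays for the convoys of $\mathcal A\times[Z]$. By Hall's theorem, they fail to exist with probability at most
$$\sum_{t=2}^W\binom Wt\binom{4W}t\Big(\frac t{4W}\Big)^{3t}\le\sum_{t=2}^W\Big(\frac t{2W}\Big)^t\le\frac2W.$$
There are at most $2^{KQ}=W/Q$ sets $\mathcal A$, so some choice of delays works for all of them. Fix it. For every job, assign to each of its convoys an index in $\{1,2,3\}$ so that the corresponding delays are distinct.

Cut $[0,1)$ into $W$ equal segments. The operations of one convoy in one segment have equal length and load at most $2/W$. By [13], they have a pass that fits in a time window of length $O(1/W)$.

We build one pass for each of the three indices. A convoy whose delay with that index is $b$ uses window number $b+t$ for segment $t$, and processes the jobs that assigned it that index. Different convoys then work on the same job in different windows. Each pass has at most $5W$ windows, and thus length $O(1)$. A fourth pass handles the zero-length operations, and Lemma 5 completes the proof. ∎

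### 5.2 Far graphs

Assume from now on that $G$ is $\gamma$-far. We show that a schedule of makespan at most $c$ would have a job with two properties, which we call flat and faithful. We then show that no job can have both.

**Codes and lists.** Let $\ell_g=Jr^{-g}$. For class $g$, cut the line into *cells* of length $\ell_g$. Cut the time interval $[0,c)$ into *slots* of length $\ell_g$ and into *microslots* of length $p_g/2$. All these intervals are half-open. The microslots of class $g$ refine its slots, and are refined by the slots of class $g+1$.

The *code* of a machine is the sequence of cells it occupies at the starts of its slots. It begins at the first cell and changes by at most one cell per step. So class $g$ has at most $3^{c/\ell_g}$ possible codes.

The machine's *list* at a stop $x$ is the set of slots at whose start it is in the cell of $x$ or an adjacent cell. We regard the class as part of the list. The list of an operation is the list of its machine at the job's location.

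Every operation covers a whole microslot of its class. We call the first such microslot its *core*. The core lies in a slot of the operation's list, and the cores on one job are disjoint.

A machine lists each slot at no more than $3J$ stops, so its lists have average size at most $3c$. Call a list *short* if it has at most $k=30c$ slots. For every code, at least $9/10$ of the lists are short.

**Tables, masses and densities.** An assignment of codes to the machines determines a *table*. Its entry $n(x,v,\tau)$ counts the machines with literal $v$ that have the short list $\tau$ at stop $x$. There are at most $R$ entries, and so at most $(m+1)^R\le e^M$ tables.

Fix a table and a job $a$ of level $i$ at location $x$. The *mass* of a short list $\tau$ of class $g\in S_a$ is
$$\mu_a(\tau)=\frac{\mathbb E_{v\in X_a}\,n(x,v,\tau)}{s_iP_g}.$$
If the codes are fixed before the operations are drawn, this is the expected total length of the operations on $a$ with list $\tau$. Each class has mass at most $1/s_i$.

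The *density* $d_g(t)$ is the mass of the class-$g$ lists containing the slot of $t$, divided by $\ell_g$. It is constant on slots and satisfies $\int d_g\le k/s_i$. For a union $H$ of class-$g$ slots,
$$\frac1k\int_Hd_g\ \le\ \mu_a(\text{class-}g\text{ lists with a slot in }H)\ \le\ \int_Hd_g.\tag{3}$$
The same holds for any subfamily of lists and its density. A slot is *light* if $d_g\le\lambda$ on it, and *heavy* if $d_g\ge1/\lambda$ on it.

**Flat jobs.** For every class $g$, let
$$f_{x,g,t}(v)=\frac1{\ell_gP_g}\sum_\tau n(x,v,\tau),$$
where $\tau$ ranges over the short class-$g$ lists containing the slot of $t$. Then $\int f_{x,g,t}(v)\,dt\le k$, and $d_g(t)=f_{x,g,t}(X_a)/s_i$ for $g\in S_a$.

Let $\varphi_g(t)$ equal $f_{x,g,t}(X_a)$ if this is at most $\lambda s_i$, and 0 otherwise. Let $b_j(g,t)$ be 1 plus the average of $\varphi_{g'}(t)$ over the $j$-interval containing $g$. Using the value $j$ from the type of $a$, define
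$$\Omega_g=\{t:\ f_{x,g,t}(X_a)\le\lambda s_i\ \text{ and }\ b_{j-1}(g,t)\le8b_j(g,t)\}.$$
A class-$g$ slot is *good* if at least half of it lies in $\Omega_g$. Good slots are light. A short list is *regular* if each of its slots is good or heavy.

For $0\le h\le k+1$, sort $S_a$ and cut it into $N_h$ equal consecutive parts, called *$h$-blocks*. These partitions are nested.

**Definition 12 (Flat Job).** A job is *flat* if its regular lists have mass at least $1/2$ and, for $1\le h\le k+1$,
$$\int_0^c\max_{h\text{-block }B}\ \sum_{g\in B}d_g(t)\mathbf 1_{\Omega_g}(t)\,dt\le\frac{200k^2}{N_h}.\tag{4}$$

**Lemma 13.** *For every table, at least half of the jobs are flat.*

*Proof.* Choose a job uniformly. Its short lists have expected mass at least $9/10$. Each class lies in $S_a$ with probability $s_i/K$, independently of $X_a$. So Lemma 9, applied to every $f_{x,g,t}$, and (3) show that lists with a slot that is neither light nor heavy have expected mass at most $2k/I=1/50$.

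Next we consider light slots that are not good. Condition on $x$, $i$ and $X_a$, and let
$$\Phi_j=\mathbb E_g\int b_j\ln b_j\,dt,$$
where $g$ is a uniform class. Then $\Phi_L\ge0$ and $\Phi_0\le2k\ln(1+s)$. Since $b_j$ is the average of $b_{j-1}$ over a $j$-interval,
$$\Phi_{j-1}-\Phi_j=\mathbb E_g\int\Big(b_{j-1}\ln\frac{b_{j-1}}{b_j}-b_{j-1}+b_j\Big)\ \ge\ \mathbb E_g\int\varphi_g\,\mathbf 1\{b_{j-1}>8b_j\}.$$
Indeed, the first integrand is nonnegative, and it is at least $b_{j-1}$ when $b_{j-1}>8b_j$. This condition is constant on each $(j-1)$-interval, where $\varphi_g$ has average less than $b_{j-1}$.

More than half of a light slot that is not good lies outside $\Omega_g$. Averaging over $j$ and using (3), the lists containing such a slot have expected mass at most $2\Phi_0/L\le1/100$. Hence the regular lists have expected mass at least $0.87$. Their mass never exceeds 1, so it is at least $1/2$ with probability at least $0.74$.

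For (4), condition also on $j$ and on the chosen $j$-interval, and let $b(t)\ge1$ be the common value of $b_j$ there. Each of the $s_i$ parts of this interval is a union of $(j-1)$-intervals. Thus, for fixed $t$, the terms $d_g(t)\mathbf 1_{\Omega_g}(t)$ of the $s_i$ chosen classes are independent, lie in $[0,\lambda]$, and have mean at most $8b(t)/s_i$.

The sum over an $h$-block has mean at most $8b(t)/N_h$, and the variances of these sums add up to at most $8\lambda b(t)$. Their expected maximum is therefore at most
$$8b(t)/N_h+\sqrt{8\lambda b(t)}\le9b(t)/N_h.$$
As $\int b\le2k$, Markov's inequality shows that (4) fails for some $h$ with probability at most $18k(k+1)/(200k^2)\le0.1$. ∎

**Tests.** We now single out lists whose operations must get in the way of later classes. Fix a table, a job $a$, an $h$-block $B$, and a union $U$ of microslots of classes smaller than $\min B$. Let $\mathcal L(h,B,U)$ consist of the regular lists of classes in $B$ that have at least $h$ slots contained in $U$. Let $\nu_g\le d_g$ be the densities of this family.

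For $h\le k$, let $B_1<B_2<\cdots$ be the $(h+1)$-blocks in $B$, and put
$$\eta=\frac{w_h}{100c},\qquad D_z=\sum_{g\in B_z}\nu_g\mathbf 1_{\Omega_g},\qquad H_z=\Big\{t:\sum_{z'>z}D_{z'}(t)\ge\eta\Big\}.$$
A slot of a class in $B_z$ is *exposed* if each of its microslots has at least $1/8$ of its length in $H_z$.

**Definition 14 (Test).** The *test* $\mathcal T(h,B,U)$ consists of the lists in $\mathcal L(h,B,U)$ all of whose good slots are exposed.

**Lemma 15.** *For a flat job, every test satisfies $\mu_a(\mathcal T(h,B,U))\ge\mu_a(\mathcal L(h,B,U))-w_h/2$.*

*Proof.* For a fixed $t$, the indices $z$ with $t\notin H_z$ form a final segment. Their values $D_z(t)$ sum to at most $\eta+\max_zD_z(t)$. By (4),
$$\sum_z\int_{[0,c)\setminus H_z}D_z\le c\eta+200k^2w_h^2.$$
We distinguish two kinds of good, unexposed slots of classes $g\in B_z$.

- *Less than a quarter of the slot lies in $H_z$.* Then at least a quarter lies in $\Omega_g\setminus H_z$. By (3), the lists of $\mathcal L(h,B,U)$ containing such a slot have total mass at most $4(c\eta+200k^2w_h^2)$.

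- *At least a quarter of the slot lies in $H_z$.* Let $\Delta_g$ be the difference between the averages of $\mathbf 1_{H_z}$ over the microslots and over the slots of class $g$. The partitions are nested, so these functions are orthogonal in $L^2[0,c)$ and $\sum_g\int\Delta_g^2\le c$. The slot has a microslot on which $|\Delta_g|\ge1/8$, so it contributes at least $p_g/128=\ell_g/(128IJ)$ to this sum. For each $z$, such slots therefore have total length at most $128IJc$. They are light and there are at most $N$ indices $z$. So the lists containing them have total mass at most $128IJc\lambda N\le128Ic\,w_h^2$.

The sum of the two bounds is $w_h/25+(800k^2+128Ic)w_h^2$. This is at most $w_h/2$, because $w_h\le3^{-k}$. ∎

**Faithful jobs.** A schedule is chosen after the operations are drawn, so masses need not match actual lengths. However, there are too few codes, tables and tests for this to matter on many jobs.

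**Definition 16 (Faithful Job).** A job $a$ is *faithful* in a schedule if, for every test $\mathcal T$ defined by the schedule's table, the operations on $a$ with lists in $\mathcal T$ have total length at least $\mu_a(\mathcal T)/2-1/N$.

**Lemma 17.** *With probability at least $0.99$ over the instance, in every schedule of makespan at most $c$, all but a $4/N$ fraction of the jobs are faithful.*

*Proof.* Fix a class $g$ and let $t_0=m/(Kp_gJ)$. Consider the following three choices, whose ranges do not depend on the drawn operations.

1. A table. There are at most $e^M\le e^{t_0}$ options.
2. Codes for the class-$g$ machines that agree with this table. There are at most $3^{cm/(K\ell_g)}\le e^{t_0}$ options, since $\ell_g=IJp_g$.
3. For each job, the class-$g$ part of one of its tests, or the empty set. The value $h$ determines the block containing $g$. The set $U$ is a union of microslots of class $g-1$, and is empty if $g=1$. With $p_0=1/I$, a job has at most $1+(k+1)2^{2c/p_{g-1}}\le e^{3c/p_{g-1}}$ options. Since $r\ge3cKJ$, there are at most $e^{t_0}$ options in total.

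Fix these choices. Let $\Upsilon$ count the class-$g$ operations whose list belongs to the set chosen for their job. It is a sum of independent indicators, and $p_g\,\mathbb E\Upsilon$ is the total mass of the chosen sets. Since $\mathbb Ee^{-\Upsilon}\le e^{-(1-1/e)\mathbb E\Upsilon}$, Markov's inequality gives
$$\Pr[\Upsilon<\mathbb E\Upsilon/2-4t_0]\le e^{-4t_0}.$$
By a union bound, this event occurs for no class and no choices, except with probability $Ke^{-M}\le0.01$.

Now take any schedule. The *deficit* of a set of lists on a job is half its mass minus the total length of the job's operations with those lists. For class $g$, choose in item 3 a set of maximum deficit for every job. These deficits are nonnegative and sum to at most $4t_0p_g=4m/(KJ)$.

Summed over all classes, the maximum deficits of a job therefore average at most $4/J=4/N^2$. Their sum exceeds $1/N$ for at most a $4/N$ fraction of the jobs, and every other job is faithful. ∎

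**Lemma 18 (Blocking).** *In a schedule of makespan at most $c$, no job is both flat and faithful.*

*Proof.* Suppose that $a$ is such a job. For a block $B$, let $U(B)$ be the union of the cores on $a$ of classes smaller than $\min B$. We prove that for each $h\le k+1$ there is an $h$-block $B$ with
$$\mu_a\big(\mathcal L(h,B,U(B))\big)\ge w_h.\tag{5}$$
For $h=k+1$ this is a contradiction, since a short list has at most $k$ slots. For $h=0$ it follows from flatness.

Assume (5) for some $h\le k$, and use the notation of the test $\mathcal T=\mathcal T(h,B,U(B))$. By Lemma 15, $\mu_a(\mathcal T)\ge w_h/2$. By faithfulness, the cores of the operations with lists in $\mathcal T$ have total length at least $w_h/8-1/(2N)$.

The heavy slots of all classes have total length at most $\lambda\sum_g\int d_g\le\lambda k$. Discard each core that lies in a heavy slot of its own class. Since cores are disjoint, the remaining ones have total length at least $w_h/10$. Each of them lies in a good slot of its list, and this slot is exposed.

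Let $C_z$ be the union of all cores on $a$ of classes in $B_z$, and let $C_{<z}=\bigcup_{z'<z}C_{z'}$. We have shown that $\sum_z|C_z\cap H_z|\ge w_h/80$. The sets $C_z$ are disjoint, so
$$\sum_z\int_{C_{<z}}\sum_{g\in B_z}\nu_g\ \ge\ \sum_z\int_{C_z}\sum_{z'>z}D_{z'}\ \ge\ \frac{\eta w_h}{80}.$$

For every $g\in B_z$, the set $C_{<z}$ is a union of class-$g$ slots. There are at most $N_{h+1}$ indices $z$. By (3), for some $z$, the lists of $\mathcal L(h,B,U(B))$ with a class in $B_z$ and a slot in $C_{<z}$ have mass at least
$$\frac{\eta w_h}{80kN_{h+1}}=\frac{w_h^4}{8000ck}\ge w_h^5=w_{h+1}.$$
The set $U(B_z)$ is the disjoint union of $U(B)$ and $C_{<z}$. So these lists have at least $h+1$ slots in $U(B_z)$, which proves (5) for $h+1$. ∎

Lemmas 13, 17 and 18 together give the following.

**Corollary 19 (Soundness).** *If $G$ is $\gamma$-far, then $\mathrm{OPT}>c$ with probability at least $0.99$.*

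### 5.3 Hardness and the gap

*Proof of Theorem 2.* Take $\gamma$ from the gap 3-coloring theorem. The instance can be sampled in time polynomial in $m$. By Lemma 11 and Corollary 19, an algorithm with ratio at most $c/C_0$ distinguishes 3-colorable graphs from $\gamma$-far graphs with bounded error.

For constant $c$, equation (2) and $|V|=(6|E|)^{2qI}$ show that $m$ is polynomial in $|E|$. A constant-factor approximation thus gives $\mathrm{NP}\subseteq\mathrm{BPP}$, which is equivalent to NP = RP.

For the second statement, let $c=\lfloor\epsilon'\log\log\log|E|\rfloor$. For a small enough constant $\epsilon'>0$, both $qI$ and $\log K$ are $O(\sqrt{\log\log|E|})$. By (2), $m\le|E|^{O(\log\log|E|)}$. In particular $c=\Omega(\log\log\log m)$, and the statement follows. ∎

*Proof of Theorem 3.* The upper bound follows from Theorem 1. For the lower bound, let $G$ be the complete graph on four vertices, which is $1/6$-far. With probability at least $0.98$, the instance has $\mathrm{LB}\le2$ and $\mathrm{OPT}>c$. By (2), it has at most $2^{2^{2^{O(c)}}}$ machines. Adding machines with only zero-length operations gives $\mathrm{OPT}/\mathrm{LB}=\Omega(\log\log\log m)$ for every large $m$. ∎

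**Remark 20 (Positive Lengths).** Zero-length operations are not essential. Give them a common positive length so small that their total is at most 1. This cannot decrease OPT, it increases LB by at most 1, and one pass of length at most 1 executes them all.

## 6 Conclusion

We showed that the approximation threshold of Routing Open Shop is $\Theta(\log\log\log m)$, unless NP has randomized algorithms running in time $n^{O(\log\log n)}$. Unconditionally, the same function describes the worst-case gap between the optimum and the standard lower bound. Both lower bounds hold on the line, where routing alone is trivial.

Our reduction is randomized, and it would be interesting to rule out a constant ratio assuming only P ≠ NP. Our constants are also large, so the best ratios for small numbers of machines remain open.
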